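# The original Osterwalder–Schrader axioms do not imply the Wightman axioms in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Schwinger functions of one scalar field on ℝ² that satisfy the 1973 Osterwalder–Schrader axioms E0–E4 but come from no Wightman theory. Already the three-point function fails to be tempered in real time. The growth of the Schwinger functions with their order can exceed the factorial growth allowed by the corrected 1975 theorem by an arbitrarily small margin. In a variant, the Schwinger functions are the moments of a probability measure.

## 1. The problem and the result

Osterwalder and Schrader [1] imposed five axioms on a sequence $(S_n)$ with $S_0=1$:

- **E0.** $S_n$ is a continuous functional on the space ${}^0\mathcal S$ of Schwartz functions vanishing to infinite order at coincident points.
- **E1–E4.** Euclidean invariance, reflection positivity, symmetry and clustering.

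Their proof that these axioms yield a Wightman theory used a false lemma. In [2] they proved the conclusion under the additional *linear growth condition*
$$|S_n(f)|\le\gamma_n|f|_{mn},\qquad \gamma_n\le C(n!)^C, \tag{1}$$
where $|\cdot|_p$ is the Schwartz norm of order $p$ and $m$ is fixed. They left open whether E0–E4 alone suffice.

Glaser [3] obtained the analytic continuation without (1). He did not obtain temperedness, and he believed that a growth assumption is needed. Nagamachi and Mugibayashi [4] avoided (1) by reconstructing hyperfunction fields. Zinoviev [5] proved equivalence with the Wightman axioms after adding a "weak spectral condition". Kravchuk, Qiao and Rychkov [6] proved temperedness of scalar correlators of up to four points from conformal field theory axioms. To my knowledge, no sequence satisfying E0–E4 without a Wightman continuation was known in any dimension $d\ge2$.

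For distinct points put $\varrho_i=\min(1,\min_{j\ne i}|x_i-x_j|)$. For time-ordered points, call $\zeta_i=x^0_{i+1}-x^0_i$ the *gaps*.

**Theorem.** There is an absolute constant $s_0$ with the following property. Let $N\ge1$ be an integer, let $s=s_0/N^2$, and let $\gamma_n>0$ satisfy $\log\gamma_n/(n\log n)\to\infty$. Then there are real continuous functions $S_n$ of $n$ distinct points of ℝ² that satisfy E0–E4 and have these properties.

1. $|S_n(x)|\le\gamma_n\prod_i\varrho_i^{-s}$.
2. Each $S_n$ extends holomorphically in the gaps to $\operatorname{Re}\zeta_i>0$.
3. There is a bounded sequence of complex configurations $P_j$, with all $\operatorname{Re}\zeta_i=\epsilon_j\to0$, such that $\epsilon_j^K|S_{2N+1}(P_j)|\to\infty$ for every $K$.

In a Wightman theory, the continued Schwinger function is the Laplace transform of a tempered distribution supported in a cone. On bounded sets it is therefore $O((\min_i\operatorname{Re}\zeta_i)^{-K})$ for some $K$ [7, Theorem IX.16]. So our $S_n$ belong to no Wightman theory.

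**Corollary.** Let $\gamma_n$ be as in the Theorem.

**(a)** In two dimensions, E0–E4 together with $|S_n(f)|\le\gamma_n|f|_{mn}$, for a suitable fixed $m$, do not imply that the three-point function has a tempered real-time boundary value.

**(b)** There is a probability measure on $\mathcal S'(\mathbb R^2)$ whose moments satisfy E0–E4 and
$$|S_n(f_1\otimes\dots\otimes f_n)|\le\gamma_n\prod_i\sup_x(1+|x|)^3|f_i(x)|,$$
but are not the Schwinger functions of a Wightman theory.

Thus $(n!)^C$ in (1) cannot be replaced by $(n!)^{C_n}$ for any sequence $C_n\to\infty$. The order three in (a) is the least possible, since the two-point function is always tempered [5]. The construction is two-dimensional, and I make no claim for $d\ge3$.

**Method.** Smirnov and Soloviev [8] determine the functional domain of an infinite series of Wick powers from the growth of its correlation functions in the tube, using a Paley–Wiener–Schwartz theorem. Like them, we work with a series of Wick powers. We build one whose growth is polynomial at Euclidean points and superpolynomial elsewhere in the tube.

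Each term lives in its own sine-Gordon model, coupled linearly to a light field $\chi$. At Euclidean points $\chi$ obeys Gaussian bounds. In real time, a vertex operator creates a soliton pair, between which $\chi$ becomes as large as a parameter $b$. The $k$-th Wick power then has size $b^k$. All the costs are powers of $b$ that do not depend on $k$.

## 2. The building block

### Definitions

Absolute constants $z_0,\beta>0$ will be fixed in Section 3, with $\nu:=\beta^2/4\pi\le10^{-3}$. For $b\ge2$ put
$$\alpha=\frac{4\pi}\beta,\quad q=\frac{\alpha-3\beta}N,\quad s=\frac{q^2}{4\pi},\quad M=b^6,\quad\epsilon=b^{-14},\quad z=z_0M^{2-\nu},$$
$$\mathsf m=\begin{pmatrix}2b^2&-b\\-b&1\end{pmatrix},\qquad \tfrac13\le\mathsf m\le3b^2 .$$
Unless stated otherwise, constants $c,C$ may depend on $N$ but not on $b$ or on any cutoff. A subscript shows further dependence.

A *domain* $D$ is a finite union of open discs and rectangles with disjoint closures. Let $\phi=(\sigma,\chi)$ be the Gaussian field with Dirichlet covariance $C_D=(-\Delta_D+\mathsf m)^{-1}$, extended by zero outside $D$. Thus
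$$C_D(f,f)=\sup_{v\in H^1_0(D)^2}\Big[2f(v)-\int(|\nabla v|^2+v\cdot\mathsf mv)\Big]. \tag{2}$$
In particular $C_D$ increases with $D$, and $C_D\le\Gamma:=(-\Delta_{\mathbb R^2}+\frac13)^{-1}$.

Write $\phi_\kappa(x)$ for the average of $\phi$ over the circle of radius $\kappa$ about $x$. Ultraviolet cutoffs satisfy $\kappa\le\frac14$. Let
$$V_D=\lim_{\kappa\to0}\kappa^{-\nu}\int_{\operatorname{dist}(y,D)<\kappa}\cos\beta\sigma_\kappa(y)\,dy,\qquad \langle F\rangle_D=\frac{E[Fe^{zV_D}]}{E[e^{zV_D}]}.$$
The limit exists in $L^2$ by the usual second-moment computation. Exponential moments are bounded below. At fixed $\kappa$, enlarging the integration region only adds a constant.

For even $k\ge16$, our observables are
$$A(x)=\kappa^{-s}\cos q\sigma_\kappa(x),\qquad B(x)=(-i\partial_t)^k\big|_{t=0}\,\kappa^{-t^2/4\pi}e^{it\chi_\kappa(x)}.$$
These are the regularized ${:}\cos q\sigma{:}$ and ${:}\chi^k{:}$. Colons always refer to this mass-independent ordering.

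### Correlation inequalities

We use the inequalities of Ginibre and Fröhlich–Park [9,10]. Weight a centered Gaussian family $X$, with covariance $\mathcal C$, by $\exp\sum_jz_j\cos X(f_j)$, where $z_j\ge0$. For real $f,g$:

- **(G1)** $\langle e^{iX(f)}\rangle\ge0$, and it increases when the $z_j$ increase or $\mathcal C$ decreases. Consequently $\langle X(f)^2\rangle$ decreases under these changes.
- **(G2)** $\langle\cos X(f)\cos X(g)\rangle\ge\langle\cos X(f)\rangle\langle\cos X(g)\rangle$.
- **(G3)** $|\langle e^{iX(f)+X(g)}\rangle|\le e^{\mathcal C(g,g)/2}\langle e^{iX(f)}\rangle$.

The last one follows by expanding the weight as a positive combination of characters. All three pass to our measures through Riemann sums and the limit defining $V_D$.

### Euclidean bounds

Suppose $\lambda$ is a finite measure and $\sup_x\int|x-y|^{-2a}d\lambda(y)<\infty$. Then
$$\int\prod_i\varrho_i^{-a}\,d\lambda^{n}\le(C_\lambda n)^n,\qquad \int\prod_i\varrho_i^{-a/2}\,d\lambda^{n}\le(C_\lambda n)^{n/2}. \tag{3}$$
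To see this, bound $\varrho_i^{-a}$ by $\sum_{j\ne i}(1+|x_i-x_j|^{-a})$ and expand. There are at most $n^n$ terms, each a graph made of trees attached to cycles. Integrate out the trees from the leaves, and bound each cycle by a power of the Hilbert–Schmidt norm of the kernel. The second inequality follows by Cauchy–Schwarz.

For charges $\mathbf q_i\in\mathbb C^2$ with $|\operatorname{Re}\mathbf q_i|\le\alpha-3\beta$, define
$$G^\kappa_D=\Big\langle\prod_{i=1}^n\kappa^{-\mathbf q_i\cdot\mathbf q_i/4\pi}e^{i\mathbf q_i\cdot\phi_\kappa(x_i)}\Big\rangle_D,\qquad r_i=\tfrac13\min(\varrho_i,M^{-1}),\qquad a_i=|\operatorname{Im}\mathbf q_i|.$$

**Lemma 1.** For distinct $x_i\in D$, the limit $G_D=\lim_{\kappa\to0}G_D^\kappa$ exists. If all $x_i$ are at distance at least 1 from $\partial D$, then
$$|G^\kappa_D|\le\prod_iCr_i^{-|\operatorname{Re}\mathbf q_i|^2/4\pi}\cdot\exp\Big(C\sum_ia_i^2+2\sum_{i<j}a_ia_j\Gamma(x_i-x_j)\Big). \tag{4}$$
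The bound persists after inserting a factor $e^{i\phi(f)}$, with $f$ real and supported outside the discs $B(x_i,r_i)$.

*Proof.* **Convergence.** In this step, constants may depend on $D$, on the external points and charges, and on upper bounds for $\mathsf m$ and $z$.

We first prove Onsager's electrostatic inequality (compare [11]). Let $e_j=\pm1$, let $y_j$ lie within $\kappa$ of $D$, and put $d_j=\min(1,\operatorname{dist}(y_j,\partial D))$. Use in (2) the test function
$$v=\Big(\beta\sum_je_jv_j,\,0\Big),\qquad v_j(x)=\frac1{2\pi}\log^+\frac{\varrho_j(y)d_j/3}{\max(|x-y_j|,\kappa)}.$$
The support of each $v_j$ avoids the other supports and the other averaging circles. This gives
$$0\le\kappa^{-p\nu}E\,e^{i\beta\sum_{j\le p}e_j\sigma_\kappa(y_j)}\le C^p\prod_j(\varrho_j(y)d_j)^{-\nu}. \tag{5}$$
By (3), the $p$-th moment of the regularized interaction is at most $(Cp)^{p/2}$. Its exponential therefore converges in every $L^r$, $r<\infty$.

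Now expand $e^{zV_D}$ in the numerator of $G^\kappa_D$. Each term is the Gaussian expectation of the external factors, which converges, times an integral over points $y_j$. The integrand is the limit of (5), multiplied by the interaction of each $y_j$ with the external charges.

We have $\|C_D(x,y)\|\le\frac1{2\pi}\log(\operatorname{diam}D/|x-y|)$, and this bound survives circle averaging. The interaction factor for $y_j$ is therefore at most $C\prod_i|y_j-x_i|^{-(2-6\nu)}$. Apply (3) with $a=2\nu$ and
$$d\lambda=d(y)^{-\nu}\prod_i|y-x_i|^{-(2-6\nu)}\,dy .$$
The $p$-th term is at most $(Cp)^{p/2}/p!$, and dominated convergence applies.

**The bound.** Remove the imaginary parts of the charges using (G3) and $C_D\le\Gamma$. A circle has $\Gamma$-energy at most $\frac1{2\pi}\log\frac1\kappa+C$, and the doubly averaged kernel is at most $2\Gamma$. This produces the exponential in (4).

For real charges, (G1) lets us shrink $D$ to the union of the discs $B(x_i,r_i)$ with $r_i>\kappa$. The factor $e^{i\phi(f)}$ becomes 1. A factor with $r_i\le\kappa$ becomes $\kappa^{-|\mathbf q_i|^2/4\pi}\le r_i^{-|\mathbf q_i|^2/4\pi}$. The remaining expectation factorizes over the discs.

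Rescaling such a disc to the unit disc extracts $r_i^{-|\mathbf q_i|^2/4\pi}$. It leaves mass matrix $r_i^2\mathsf m\le1$ and activity $zr_i^{2-\nu}\le z_0$. The first step then bounds the numerator by an absolute constant, and the denominator is at least 1. ∎

For a product of at most $n$ observables, apply Cauchy's estimate to each $B(x_i)$ on the circle $|t_i|=(n\log\frac1{r_i})^{-1/2}$. Since $\Gamma(x_i-x_j)\le C(\log\frac1{r_i}\log\frac1{r_j})^{1/2}$, we obtain
$$\Big|\Big\langle\prod_{i\in I}A(x_i)\prod_{i\in I'}B(x_i)\Big\rangle_D\Big|\le\prod_{i\in I}Cr_i^{-s}\prod_{i\in I'}C_k\Big(n\log\frac1{r_i}\Big)^{k/2}. \tag{6}$$
The same estimate holds for Wick powers of any degree.

### Infinite volume

For real charges, $G_D$ decreases with $D$ by (G1). Hence $G=\lim_{D\uparrow\mathbb R^2}G_D$ exists and is Euclidean invariant.

It also clusters. Let $Q,Q'$ be configurations of real charges in a disc $D$, and let $Q'_a$ be the translate of $Q'$ by $a$. For large $|a|$, (G1) gives
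$$G(Q\cup\pm Q'_a)\le G_D(Q)G_D(Q'),$$
where the sign acts on the charges. By (G2), the average of the two left sides is at least $G(Q)G(Q')$. Let $|a|\to\infty$ and then $D\uparrow\mathbb R^2$. Both left sides must tend to $G(Q)G(Q')$.

By (4) and Vitali's theorem in the variables $t_i$, existence, invariance and clustering extend to all correlations of $A$ and $B$. We call this infinite-volume theory the *block* with parameters $(k,b)$.

## 3. Screening

We need a form of Debye screening (compare [12,13]), which we prove directly.

**Lemma 2.** There are $J,\eta>0$ with the following property. Let $w>0$ be even and $2\pi$-periodic, and suppose the probability measure proportional to $w(u)\,du$ on $[-\pi,\pi)$ gives mass less than $\eta$ to $\{|u|>\eta\}$. For a box $\Lambda\subset\mathbb Z^2$, consider the probability measure proportional to
$$e^{-\frac J2\sum_e(\nabla_e\theta)^2}\prod_{x\in\Lambda}w(\theta_x)\,d\theta_x,\qquad\theta=0\text{ outside }\Lambda .$$
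Then $|\langle\theta_x\theta_y\rangle|\le Ce^{-|x-y|_1}$, uniformly in $\Lambda$ and $w$.

*Proof.* Write $\theta_x=2\pi n_x+u_x$, and add sources $\sum_et_e\nabla_e\theta$ with complex $|t_e|\le1$. An integer field on the edges touching $\Lambda$ has the form $\nabla n$ exactly when its curl vanishes on every plaquette. Impose this constraint by integrating over independent uniform plaquette angles $\psi$. Up to a constant, the partition function becomes $E\prod_e(1+F_e)$, where the $u_x$ are now independent and
$$1+F_e=\sum_{m\in\mathbb Z}e^{im\nabla^*_e\psi}\exp\Big(-\frac J2(2\pi m+\nabla_eu)^2+t_e(2\pi m+\nabla_eu)\Big).$$

For $J\ge1$, $F_e$ is bounded by an absolute constant. On the event $|\nabla_eu|\le2\eta$, which has probability at least $1-2\eta$, it is as small as we wish if we take first $J$ large and then $\eta$ small. So we can arrange $\|F_e\|_{13}\le\delta$ for any given $\delta>0$.

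Call two edges adjacent if they share a site or a plaquette. Each edge has at most 12 neighbours, so the edges split into 13 classes of independent variables. Hölder's inequality gives $|E\prod_{e\in\gamma}F_e|\le\delta^{|\gamma|}$ for every set of edges $\gamma$. These expectations factorize over connected components, so the partition function is that of a hard-core polymer gas.

For small $\delta$, the Kotecký–Preiss theorem [14] expands its logarithm in clusters. The clusters that contain a given edge and have size at least $r$ have total absolute weight at most $Ce^{-r}$. Cauchy's estimate in $t_e,t_{e'}$ gives
$$|\langle\nabla_e\theta\,\nabla_{e'}\theta\rangle|\le Ce^{-|e-e'|_1},$$
where distance is measured between midpoints and the means vanish by symmetry.

If $x^0\le y^0$, write $\theta_x$ as a sum of gradients along the ray from $x$ in the negative 0-direction. Write $\theta_y$ as a sum along the ray from $y$ in the positive 0-direction. Summing the last bound proves the lemma. ∎

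**Lemma 3.** One can fix $z_0$ and $\beta$ so that, for all $b$, all $D$ and all real $f\in H^{-1}$,
$$\langle\sigma(f)^2\rangle_D\le C\int\frac{|\hat f(p)|^2}{p^2+M^2}\,d^2p .$$
In particular, the time-zero field satisfies $\langle\sigma(0,h)^2\rangle_D\le C\|h\|_2^2/M$.

*Proof.* Rescale so that $M=1$ and $z=z_0$. By (G1) we may take $D$ to be a large square tiled by the cells $4x+[-2,2]^2$, $x\in\Lambda$. We may also replace the covariance of $\sigma$ by $(-\Delta_D)^{-1}$, and keep the interaction only in the discs $B(4x,\frac12)$.

For $v\in H^1_0(D)$, let $\bar v_x$ be its mean over $\partial B(4x,1)$. Apply the Poincaré and trace inequalities on two adjacent cells with their unit discs removed. Summing gives, with an absolute $c_0>0$,
$$\int|\nabla v|^2\ge\sum_x\int_{B(4x,1)}|\nabla v|^2+c_0\sum_e(\nabla_e\bar v)^2 .$$

Assume $J\beta^2\le c_0$. By the variational formula, the covariance of $\sigma$ on the closed unit discs is at most that of $\theta_x/\beta+\xi_x$. Here $\theta$ is the lattice Gaussian field with stiffness $J$. The $\xi_x$ are independent Neumann free fields on the unit disc with zero boundary mean, whose kernel is $-\frac1{2\pi}\log(|u-u'||1-u\bar u'|)$ in complex notation.

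By (G1) we may pass to this larger covariance at fixed interaction cutoff $\kappa$. Integrating out the $\xi_x$ gives the measure of Lemma 2, with
$$w(\theta)=E\exp\Big(z_0\kappa^{-\nu}\int_{B(0,1/2)}\cos(\theta+\beta\xi_\kappa)\Big).$$
As $\beta\to0$, the exponent tends to $\frac\pi4z_0\cos\theta$ in $L^2$, uniformly in $\theta$ and $\kappa$. Its exponential moments are uniformly bounded by (3) and (5), because the covariance of $\xi$ dominates the Dirichlet covariance. Hence $w\to\exp(\frac\pi4z_0\cos\theta)$ uniformly.

Fix $z_0$ large and then $\beta$ small, so that Lemma 2 applies. The quadratic form $\mathcal V(f)=\lim_{D\uparrow\mathbb R^2}\langle\sigma(f)^2\rangle_D$ is an increasing limit. It is translation invariant and at most $\Gamma$. If $\omega$ is the uniform probability measure on the unit circle, we have shown
$$\mathcal V\Big(\sum_xa_x\,\omega(\cdot-4x)\Big)\le C\sum_xa_x^2 .$$
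Averaging over translates of the lattice gives $\mathcal V(F*\omega)\le C\|F\|_2^2$. Since $\hat\omega\ge\frac34$ on $|p|\le1$, the Fourier multiplier of $\mathcal V$ is bounded there. For $|p|\ge1$, use $\mathcal V\le\Gamma$. ∎

## 4. Hamiltonians and analytic continuation

Consider the Dirichlet strip $\mathbb R\times(-l,l)$, $l\ge3$. Let $H_0$ be its free Hamiltonian, acting on $L^2$ of the time-zero Gaussian field, and let
$$V=\int_{-l}^l{:}\cos\beta\sigma{:}(0,y)\,dy .$$
By (3) and (5) on a segment, $e^{\pm V}\in L^p$ for all $p<\infty$. The theory of hypercontractive semigroups [15,16] then gives the following facts.

- $H_0-zV$ is essentially self-adjoint on $D(H_0)\cap D(V)$ and bounded below. We shift its closure $H$ so that $\inf\operatorname{spec}H=0$.
- $H$ has a unique normalized ground state $\Omega>0$, which lies in every $L^p$, $p<\infty$. Hence $V\Omega\in L^2$ and $\Omega\in D(H_0)$.
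- The Feynman–Kac formula holds. A functional $F$ on a time slab defines an operator of norm at most a constant times $\|F\|_p$, for some $p<\infty$. The constant may depend on $b$, $l$ and the slab.

Write $\langle\cdot\rangle_l$ for the expectation of the ground-state process.

This expectation is the limit of $\langle\cdot\rangle_D$ for $D=(-L,L)\times(-l,l)$ as $L\to\infty$. Indeed, pinning the field at time $L$ multiplies the Gaussian law at time $L-1$ by a Mehler kernel. This kernel is bounded, since $e^{-H_0}$ is trace class. Each end slab therefore contributes a fixed nonzero vector $\Xi\ge0$ in $L^2$, and $e^{-tH}\Xi\to\langle\Omega,\Xi\rangle\Omega$. Consequently (4), (6) and Lemma 3 hold for $\langle\cdot\rangle_l$.

For $O\in\{A,B\}$, $\kappa<\tau$ and $|y|\le l-1$, let $X_O(\tau,y)$ be the operator of the slab $[-\tau,\tau]$ with $O(0,y)$ inserted. It is bounded and self-adjoint. Formally it equals $e^{-\tau H}O(0,y)e^{-\tau H}$.

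**Lemma 4.** Uniformly in $\kappa,l,y,b$,
$$\|X_A(\tau,y)\|\le C\min(\tau,M^{-1})^{-s},\qquad\|X_B(\tau,y)\|\le C_{k,\tau}M^s .$$

*Proof.* We use multiple reflections, as in [17]. The vectors $\psi=e^{i\phi(0,f)}\Omega$ are total. By the spectral theorem it suffices to bound $\limsup_n\|X^n\psi\|^{1/n}$ for them.

The quantity $\|X^n\psi\|^2$ is the expectation of $2n$ observables spaced $2\tau$ apart on a line, with a phase factor at each end. For these points $\sum_{i<j}\Gamma(x_i-x_j)\le C_\tau n$. Apply (4), using for $B$ Cauchy's estimate on $|t_i|=\min(1,q)$. ∎

When all gaps are at least $2\tau$, a time-ordered correlation in the strip equals
$$\langle\Omega,X_{O_1}e^{-(\zeta_1-2\tau)H}X_{O_2}\cdots e^{-(\zeta_{n-1}-2\tau)H}X_{O_n}\Omega\rangle. \tag{7}$$
By Lemma 4, the limit $L\to\infty$ above is uniform in $\kappa$, so it commutes with $\kappa\to0$. Thus (7) converges to the correlation of the block when we let $\kappa\to0$ and then $l\to\infty$.

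This has two consequences. First, the block is reflection positive. Second, by Vitali's theorem, (7) also converges for complex gaps. The correlations of the block therefore extend holomorphically to $\operatorname{Re}\zeta_i>0$, and for $O_i\in\{M^{-s}A,M^{-s}B\}$,
$$|\langle O_1\cdots O_n\rangle(\zeta)|\le C_{k,\tau}^n\qquad(\operatorname{Re}\zeta_i\ge2\tau), \tag{8}$$
uniformly in $b$ and in the spatial coordinates.

We also need a one-sided bound on
$$Y=\int_{-1/2}^{1/2}{:}\chi^k{:}(0,y)\,dy .$$
Write $Y_\pm$ for its positive and negative parts.

**Lemma 5.** $Y_-\le H+C_kb^2$ as quadratic forms, uniformly in $l$.

*Proof.* The ground-state process is also the limit of the Gaussian measure on the strip with the interaction switched on for $|x^0|<L$. We work in this measure.

Let $\mathcal L$ be minus the Dirichlet Laplacian of the strip. Completing the square gives
$$\chi=\chi_0+v,\qquad v=b(\mathcal L+1)^{-1}\sigma,$$
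where $\chi_0$ is a free field of mass 1, independent of $\sigma$. In the Gaussian measure, $\sigma$ has covariance at most $(\mathcal L+b^2)^{-1}$. So the Gaussian covariance of $v$ is bounded both by $(\mathcal L+1)^{-1}$ and by $b^2(\mathcal L+1)^{-3}$.

Let $T\ge1$. Choose a smooth cutoff $g$ with $|g|+|\nabla g|\le C$, equal to 1 near $[0,T]\times[-\frac12,\frac12]$ and supported in the unit neighbourhood of this rectangle. Consider the Gaussian covariance operator of $gv$ on $H^1_0$. By the first bound, its norm is at most $C$. By the second bound and the sine expansion in $y$, its trace is at most $Cb^2T$.

The exponential of a positive quadratic form is an increasing limit of positive mixtures of linear exponentials. By (G3), there is therefore an absolute $a>0$ such that, also in the interacting measure,
$$\langle e^{a\|gv\|_{H^1}^2}\rangle\le e^{Cb^2T}.$$

Put $p=1+1/(2a)$ and $\Phi=\exp\int_0^TY_-(t)\,dt$. The Cameron–Martin formula and Hölder's inequality give
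$$E_{\chi_0}\Phi(\chi_0+v)=E_{\chi_0}\Phi(\chi_0+gv)\le\|\Phi(\chi_0)\|_p\,e^{a\|gv\|^2_{H^1}} .$$

For a free field of mass at least 1 and a time-zero function $U$, the Gaussian logarithmic Sobolev inequality [18] gives $E\exp\int_0^TU(t)\,dt\le(Ee^{2U})^{T/2}$. Moreover, $Y(\chi_0)$ is the integral of a monic Wick polynomial of even degree whose coefficients are bounded uniformly in $l$. Nelson's estimate, together with conditioning from the full plane [16], gives $Ee^{2pY_-(\chi_0)}\le C_k$. Hence $\langle\Phi\rangle\le e^{C_kb^2T}$.

For $U=\min(Y_-,n)$, it follows that $\langle\Omega,e^{-T(H-U)}\Omega\rangle\le e^{C_kb^2T}$. The semigroup preserves positivity and $\Omega>0$, so $H-U\ge-C_kb^2$. Let $n\to\infty$. ∎

## 5. The real-time estimate

### An approximate solution of the Schrödinger equation

Fix $0\le\rho\in C_c^\infty(-1,1)$ with integral 1, and put $\rho_\epsilon=\epsilon^{-1}\rho(\cdot/\epsilon)$. For $0\le t\le1$ define $u=(u_1,bw)$ by
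$$u_1(t,y)=\frac\alpha2\int_{y-t}^{y+t}\rho_\epsilon,\qquad(\Box+1)w=u_1,\qquad w(0,\cdot)=\dot w(0,\cdot)=0,$$
where $\Box=\partial_t^2-\partial_y^2$. Then $u$ is smooth and supported in $|y|\le1+\epsilon$. Since $\Box u_1=0$,
$$(\Box+\mathsf m)u=(h_t,0),\qquad h_t=b^2(2u_1-w),\qquad\|h_t\|_2\le Cb^2 .$$

For $|y|\le t-\epsilon$ we have $u_1=2\pi/\beta$, which is exactly one period of the interaction. For $|y|\ge t+\epsilon$ we have $u_1=0$.

Inside the forward cone, the retarded kernel of $\Box+1$ is $\frac12J_0(\sqrt{t^2-y^2})$. It lies between $\frac38$ and $\frac12$ for $t\le1$. Therefore
$$c\le w(1,y)\le C\qquad(|y|\le\tfrac12). \tag{9}$$

Let $\Pi$ be the momentum conjugate to the time-zero field, and let
$$U_t=\exp i\big(\phi(0,\dot u_t)-\Pi(u_t)\big).$$
This Weyl operator shifts $(\phi,\Pi)$ by $(u_t,\dot u_t)$. In particular $U_0=e^{i\alpha\sigma(0,\rho_\epsilon)}$.

**Lemma 6.** For some real $\vartheta$, $\|e^{-iH}U_0\Omega-e^{i\vartheta}U_1\Omega\|\le C/b$.

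*Proof.* We have $U_t\Omega\in D(H_0)\cap D(V)$. The commutation relations give, with a real scalar $c(t)$,
$$U_t^*(H-i\partial_t)U_t\Omega=\big[\sigma(0,h_t)-z\big(V(\sigma+u_1)-V(\sigma)\big)+c(t)\big]\Omega .$$

By Lemma 3, $\|\sigma(0,h_t)\Omega\|\le Cb^2M^{-1/2}=C/b$.

The difference of the potentials equals $\operatorname{Re}\int(e^{i\beta u_1}-1)\,{:}e^{i\beta\sigma}{:}\,dy$. Its integrand is supported on a set of length at most $4\epsilon$. By (4) with charges $(\pm\beta,0)$,
$$z\|(V(\sigma+u_1)-V(\sigma))\Omega\|\le CzM^\nu\epsilon^{1-\nu}\le Cb^{-2+14\nu}\le C/b .$$
Absorb $c(t)$ into a phase and apply Duhamel's formula. ∎

### Producing this state with local fields

From now on $b$ is large, depending on $k$ and $N$, and $\kappa\le\epsilon/3$. Put $X_A=X_A(\epsilon/2,0)$ and
$$\Psi=\epsilon^{Ns}e^{-\epsilon H/2}X_A^N\Omega .$$
By Lemma 4,
$$\|\Psi\|\le C,\qquad\langle\Psi,H\Psi\rangle\le C/\epsilon=Cb^{14}. \tag{10}$$

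**Lemma 7.** $\langle U_0\Omega,\Psi\rangle\ge cb^{-1/2}$.

*Proof.* The inner product equals
$$\epsilon^{Ns}\Big\langle e^{-i\alpha\sigma(0,\rho_\epsilon)}\prod_{j=1}^NA(j\epsilon,0)\Big\rangle_l .$$
Expand the cosines into exponentials. Every term is nonnegative by (G1), so we keep only the one in which all $N$ charges are $+q$. By (G1) again, this term decreases if we remove the interaction and enlarge the covariance to $\Gamma$.

Its source $f$ has total charge $Nq-\alpha=-3\beta$. Since $\Gamma(x)=-\frac1{2\pi}\log|x|+O(1)$ near zero,
$$\Gamma(f,f)=\frac{9\beta^2}{2\pi}\log\frac1\epsilon+\frac{Nq^2}{2\pi}\log\frac\epsilon\kappa+O(1).$$
The inner product is therefore at least
$$2^{-N}(\epsilon/\kappa)^{Ns}e^{-\Gamma(f,f)/2}\ge c\,\epsilon^{9\nu}=c\,b^{-126\nu}\ge c\,b^{-1/2}.\qquad∎$$

Let $P(\epsilon,y)$ be the configuration of $2N+1$ points with gaps
$$(\underbrace{\epsilon,\dots,\epsilon}_{N-1},\ \epsilon-i,\ \epsilon+i,\ \underbrace{\epsilon,\dots,\epsilon}_{N-1}),$$
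in which the middle point has spatial coordinate $y$ and the others have spatial coordinate 0.

**Proposition 8.** For even $k\ge16$ and all large $b$, there is $y\in[-\frac12,\frac12]$ with the following property. In the continued $(2N+1)$-point function of the block field $aA+a'B$ at $P(\epsilon,y)$, the coefficient of $a^{2N}a'$ has modulus at least $c_kb^{k-1}$.

*Proof.* We start in the strip. Put $\Psi_1=e^{-iH}\Psi$. Lemmas 6 and 7 give
$$|\langle U_1\Omega,\Psi_1\rangle|\ge cb^{-1/2}.$$

The binomial formula for Wick powers gives $U_1^*YU_1=\mu+R$, where
$$\mu=b^k\int_{-1/2}^{1/2}w(1,y)^k\,dy\ge c_kb^k,\qquad\|R\Omega\|\le C_kb^{k-1}(\log b)^{k/2}.$$
These bounds follow from (9) and from (6) for the Wick powers of degree $1,\dots,k$.

Let $E_\mu$ be the projection onto $\{Y\ge\mu/2\}$. Chebyshev's inequality gives
$$\|(1-E_\mu)U_1\Omega\|\le C_kb^{-1}(\log b)^{k/2}.$$
Since $\|\Psi_1\|\le C$, it follows that $\|E_\mu\Psi_1\|\ge cb^{-1/2}$. Hence $\langle\Psi_1,Y_+\Psi_1\rangle\ge c_kb^{k-1}$.

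On the other hand, Lemma 5 and (10) give $\langle\Psi_1,Y_-\Psi_1\rangle\le C_kb^{14}$. As $k\ge16$, we obtain, uniformly in $l$ and $\kappa$,
$$\langle\Psi_1,Y\Psi_1\rangle\ge c_kb^{k-1}. \tag{11}$$

The coefficient of $a^{2N}a'$ is a sum over the $2N+1$ positions of $B$. By (7), the term with $B$ in the middle is
$$\langle e^{-iH}X_A^N\Omega,\ X_B(\epsilon/2,y)\,e^{-iH}X_A^N\Omega\rangle .$$
As $\kappa\to0$, $\int_{-1/2}^{1/2}B(0,y)\,dy\to Y$ in every $L^p$, $p<\infty$. So $\int_{-1/2}^{1/2}X_B\,dy\to e^{-\epsilon H/2}Ye^{-\epsilon H/2}$ in operator norm. By (11), the $y$-integral of this term is at least $c_k\epsilon^{-2Ns}b^{k-1}$ in the limit.

In each of the other $2N$ terms, the middle operator is $X_A(\epsilon/2,y)$, whose norm is at most $C\epsilon^{-s}$. The factors $e^{-iH}$ are unitary, and the squared norms of the two remaining vectors are Euclidean correlations bounded by (6). Each such term is therefore at most $C_k\epsilon^{-2Ns}(\log b)^{k/2}$.

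For large $b$, the $y$-integral of the coefficient thus has modulus at least $c_kb^{k-1}$. Lemma 4 and dominated convergence allow us to let $l\to\infty$. ∎

## 6. Summing the series

*Proof of the Theorem.* Put $n_0=2N+1$, $k_j=2j+14$ and $\epsilon_0=1$. We take independent blocks with parameters $(k_j,b_j)$ and form the field
$$\varphi=\sum_{j\ge1}c_jM_j^{-s}\big(a_j\,{:}\cos q\sigma_j{:}+a'_j\,{:}\chi_j^{k_j}{:}\big),\qquad a_j,a_j'\in[0,1].$$
Let $S^{(j)}_n$ be the Schwinger functions of the $j$-th partial sum. They are defined by summing, over all assignments of the $n$ points to blocks, the product of the block correlations. We choose the parameters inductively, and at each step we choose $c_j$ before $b_j$.

**Choice of $c_j$.** By (6), each factor $M^{-s}(aA+a'B)(x_i)$ in a correlation of at most $n$ points contributes at most $C_kn^{k/2}\varrho_i^{-s}$. Here $C_k$ does not depend on $b$ or on $a,a'\in[0,1]$. Choose $c_j>0$ so small that two conditions hold.

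First,
$$c_jC_{k_j}n^{k_j/2}\le2^{-j}\gamma_n^{1/n}\qquad\text{for all }n\ge1. \tag{12}$$
This is possible because $\gamma_n^{1/n}$ grows faster than every power of $n$.

Second, whatever $b_j,a_j,a_j'$ may be,
$$|S_n^{(j)}-S_n^{(j-1)}|\le2^{-j}\qquad\text{if }n\le\max(j,n_0)\text{ and all }\operatorname{Re}\zeta_i\ge\epsilon_{j-1}. \tag{13}$$
This is possible because (8) is uniform in $b$.

**Choice of $b_j,a_j,a_j'$.** For large $b_j$, let $P_j=P(\epsilon_j,y_j)$ be given by Proposition 8, with $\epsilon_j=b_j^{-14}$. The value $S^{(j)}_{n_0}(P_j)$ is a polynomial of degree at most $n_0$ in $(a_j,a_j')$. Its terms of degree $n_0$ come from block $j$ alone. One of its coefficients therefore has modulus at least
$$c'_j\,b_j^{k_j-1-6sn_0},$$
with $c_j'>0$ independent of $b_j$.

On polynomials of degree at most $n_0$, the supremum over $[0,1]^2$ controls all coefficients. So we can choose $b_j\ge2b_{j-1}$, and then $a_j,a_j'$, such that
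$$|S^{(j)}_{n_0}(P_j)|\ge b_j^{k_j-2-6sn_0}. \tag{14}$$

**The limit.** By (12), $S_n^{(j)}\prod_i\varrho_i^{s}$ converges uniformly on configurations of distinct points. The limit $S_n$ of $S_n^{(j)}$ satisfies assertion 1, with $s_0=(\alpha-3\beta)^2/4\pi$.

By (13), the continued functions converge uniformly on every region $\operatorname{Re}\zeta_i\ge\tau>0$, and the limit is bounded there. This proves assertion 2.

By (13) and (14),
$$|S_{n_0}(P_j)|\ge\epsilon_j^{-(k_j-2-6sn_0)/14}-1 .$$
Since $k_j\to\infty$, this proves assertion 3.

**The axioms.** Euclidean invariance, symmetry, reflection positivity and clustering hold pointwise for each block. They pass to finite sums of independent blocks, with reflection positivity obtained by taking tensor products. They pass to $S_n$ by the uniform convergence just noted.

To see that $S_n$ is continuous, choose axes along each of which the given points have distinct coordinates. Euclidean invariance, the bounded holomorphic extension and Cauchy's estimate make $S_n$ locally Lipschitz in both sets of coordinates.

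For $f\in{}^0\mathcal S$, Taylor's formula about the nearest diagonal gives
$$|f(x)|\le C^n|f|_{mn}\prod_i\varrho_i^{s}(1+|x_i|)^{-3},\qquad m=\lceil s\rceil+3 .$$
Hence
$$|S_n(f)|\le C^n\gamma_n|f|_{mn}, \tag{15}$$
which gives E0. The smeared forms of E1–E4 follow from the pointwise forms by dominated convergence. For E4, note that each $\varrho_i$ is at least the minimum of 1 and the smallest time gap, and spatial translations leave this minimum unchanged. ∎

*Proof of the Corollary.* We may replace $\gamma_n$ by $\gamma_n/(Cn)^n$ without affecting the hypothesis. Part (a) then follows from (15) with $N=1$.

For (b), take $N$ so large that $s<1$. By (3) with $d\lambda=(1+|x|)^{-3}dx$, the functions $S_n$ are integrable against all Schwartz functions and satisfy the stated bound.

Consider the $j$-th partial sum with cutoff $\kappa$ in a disc $D$, restricted to points at distance at least 1 from $\partial D$. It is a random tempered distribution. By (6) and (12), its moments obey the bound in assertion 1, uniformly in $\kappa$, $D$ and $j$. By dominated convergence, they tend to $S_n$ when we let $\kappa\to0$, then $D\uparrow\mathbb R^2$, then $j\to\infty$.

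The uniform second-moment bound makes these laws tight in a Hilbert space of tempered distributions. The bounds on higher moments give uniform integrability. Successive subsequential limits therefore yield a probability measure with moments $S_n$. ∎
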